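\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\title[Growth of Hamiltonian diffeomorphisms of tori]%
	{Growth of Hamiltonian diffeomorphisms of tori beyond the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\mathop{\mathrm{vol}}\nolimits}
\newcommand{\End}{\mathop{\mathrm{End}}\nolimits}
\newcommand{\Symp}{\mathop{\mathrm{Symp}}\nolimits}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\begin{abstract}
We prove that the differential of the $n$th iterate of a non-trivial Hamiltonian diffeomorphism of a symplectic torus grows strictly faster than $\sqrt{n}$.
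More generally, Polterovich's growth bound in terms of the symplectic filling function is never sharp when the fundamental group is virtually nilpotent.
\end{abstract}

\maketitle

\tableofcontents


\section{Introduction}

Let $\omega$ be a translation-invariant symplectic form on $\T^{2d}=(\R/\mathbb{Z})^{2d}$.
The \textit{growth sequence} of a diffeomorphism $f$ is $\Gamma_n(f)=\max_z\lVert d_zf^n\rVert$, where $n\geq 1$.
We prove the following.

\begin{theorem}\label{theorem:main}
Let $f\neq\id$ be a Hamiltonian diffeomorphism of $(\T^{2d},\omega)$.
Then
\[
	\lim_{n\to\infty}\frac{\Gamma_n(f)}{\sqrt{n}}=\infty.
\]
Moreover, there is a constant $c>0$ such that for all $n\geq 2$,
\[
	\max_{1\leq j\leq n}\frac{\Gamma_j(f)}{\sqrt{j}}\geq c\,(\log n)^{1/(4d+6)}.
\]
\end{theorem}

In \cite[Theorem 1.4.A]{P}, L. Polterovich proved that every Hamiltonian diffeomorphism $f\neq\id$ of a closed symplectic manifold with $\pi_2=0$
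satisfies $\Gamma_n(f)\geq c\,v(n)$, where $v$ is the symplectic filling function.
On symplectically hyperbolic manifolds this bound is linear and sharp (see also \cite{Ba}).
On tori it reads $\Gamma_n(f)\geq c\sqrt{n}$.
L. Polterovich and J.-C. Sikorav \cite{PS} improved it to a linear bound on $\T^2$.
For $d\geq 2$, linear growth is known when the orbits in $\R^{2d}$ stay within a uniformly bounded distance of their initial points \cite[Theorem 1.5.B]{P}.
As far as we know, $c\sqrt{n}$ has remained the best bound valid for all $f$.

Theorem \ref{theorem:main} decides the question of whether that bound is sharp: no Hamiltonian diffeomorphism attains it, even along a subsequence.
We do not obtain linear growth, or any exponent larger than $1/2$.
In particular, the problem posed in \cite[1.4.C]{P}, whether the growth can fail to be linear, is not settled here for $\T^{2d}$ with $d\geq 2$.

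As in \cite{P}, we start from an action difference that grows linearly under iteration.
It is the area enclosed by a loop of length $O(\Gamma_n(f))$, and the isoperimetric inequality then gives the square root.
That inequality is sharp only for loops whose diameter is comparable to their length.
We show that the loops in question have much smaller diameter, unless the growth is already linear.
Two ideas from smooth dynamics enter.
The invariance of rescaled limits of a cocycle was used by K. Fr\k{a}czek \cite{Fr} for the derivative cocycle,
and almost orthogonal Lipschitz functions were used by K. Fr\k{a}czek and L. Polterovich \cite{FP} to bound the growth of mixing maps.

A more general statement is Theorem \ref{theorem:main2} in Section \ref{section:main}.
It implies that $\Gamma_n(f)/v(n)\to\infty$ whenever the fundamental group is virtually nilpotent (Corollary \ref{corollary:nilpotent}),
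and it also covers the manifolds of Example \ref{example}.


\section{Preliminaries}\label{section:preliminaries}

This section fixes notation, recalls the action difference, and proves a refined isoperimetric inequality.

\subsection{Conventions and notation}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $m$ with $\pi_2(M)=0$.
We fix an $\omega$-compatible Riemannian metric; another metric would change $\Gamma_n(f)$ by a bounded factor.
Every symplectomorphism $f$ preserves the Riemannian volume, so $\Gamma_n(f)\geq 1$.
We also have $\Gamma_n(f^{-1})=\Gamma_n(f)$, so our growth sequence agrees with that of \cite{P}.

Let $\wt{M}$ be the universal cover of $M$.
Functions and forms on $M$ and their lifts to $\wt{M}$ are denoted by the same letters.
Since $\wt{M}$ is $2$-connected, $\omega$ has a primitive $\lambda$ on $\wt{M}$.
The \textit{area} of a loop $\ell$ in $\wt{M}$ is $\int_\ell\lambda$; it does not depend on the choice of $\lambda$.
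Fix $p\in\wt{M}$ and let $B(s)$ be the ball of radius $s$ about $p$.
Following \cite[Section 1.2]{P}, put
\[
	u(s)=\inf_{\lambda}\,\sup_{z\in B(s)}\lvert\lambda_z\rvert,
\]
where the infimum is over all primitives of $\omega$.
The \textit{symplectic filling function} $v$ is the inverse of the increasing function $s\mapsto su(s)$.

We call a closed $2$-form on $M$ \textit{hyperbolic} if it has a bounded primitive on $\wt{M}$.
The letters $C$ and $c$ stand for positive constants that may change from line to line.
They may depend on $M$, on $f$ and on the fixed auxiliary data, but never on the number of iterations.


\subsection{Action difference}

Let $\Symp_0(M,\omega)$ be the identity component of the symplectomorphism group.
A fixed point $z$ of $f\in\Symp_0(M,\omega)$ is \textit{of contractible type}
if there is a symplectic isotopy $\{f_t\}$ from $\id$ to $f$ for which the loop $t\mapsto f_t(z)$ is contractible.
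By Floer's theorem \cite{Fl}, every Hamiltonian diffeomorphism of $M$ has such a fixed point (see \cite[Example 1.3.A]{P}).

Let $\tilde{f}$ be a lift of $f$ to $\wt{M}$ with fixed points $x$ and $y$, and let $\gamma$ be a smooth path from $x$ to $y$.
The \textit{action difference} is
\[
	\delta(\tilde{f};x,y)=\int_{\tilde{f}\circ\gamma}\lambda-\int_{\gamma}\lambda.
\]
It does not depend on $\gamma$, because $\tilde{f}^{\ast}\lambda-\lambda$ is exact.
Applying this to the paths $\tilde{f}^j\circ\gamma$ with $0\leq j<n$ and summing, we get
\begin{equation}\label{eq:homogeneity}
	\delta(\tilde{f}^n;x,y)=n\,\delta(\tilde{f};x,y).
\end{equation}
Floer theory enters only through the next theorem, which rests on the work of M.~Schwarz \cite{S}.

\begin{theorem}[{\cite[Theorem 2.1.C]{P}}]\label{theorem:action}
Let $f\in\Symp_0(M,\omega)\setminus\{\id\}$ have a fixed point of contractible type.
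Then $f$ has a lift $\tilde{f}$ to $\wt{M}$ with fixed points $x$ and $y$ such that $\delta(\tilde{f};x,y)\neq 0$.
\end{theorem}


\subsection{Symplectic forms of finite depth}

Let $w\geq 2$ be an integer and let $V=V^0\oplus\cdots\oplus V^w$ be a finite-dimensional graded Euclidean space.
We write $\End^k$ for the space of endomorphisms of $V$ that raise the degree by exactly $k$, and we put $\End^+=\End^1\oplus\cdots\oplus\End^w$.
We use the Hilbert--Schmidt norm on endomorphisms.
Note that
\begin{equation}\label{eq:central}
	AE=EA=0\quad\text{for all $A\in\End^+$ and $E\in\End^w$.}
\end{equation}

\begin{definition}\label{definition:depth}
The form $\omega$ has \textit{depth at most $w$} if there exist a space $V$ as above, an $\End^+$-valued $1$-form $\Theta$ on $M$,
a non-zero $E\in\End^w$ and a hyperbolic $2$-form $\eta$ such that
\begin{equation}\label{eq:curvature}
	d\Theta+\Theta\wedge\Theta=(\omega-\eta)E.
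\end{equation}
\end{definition}

Given such data, let $\alpha$ be the $\End^1$-component of $\Theta$.
The $\End^1$-component of \eqref{eq:curvature} reads $d\alpha=0$.
Hence there is a function $h\colon\wt{M}\to\End^1$ with $dh=\alpha$.
The following estimate is proved by means of Chen's iterated integrals \cite{C}.

\begin{lemma}\label{lemma:area}
Let $\ell\colon[0,1]\to\wt{M}$ be a piecewise smooth loop of length $L$, and put $D=\max_t\lvert h(\ell(t))-h(\ell(0))\rvert$.
Then
\[
	\left\lvert\int_\ell\lambda\right\rvert\leq C\,(1+L)^{w-1}(1+D),
\]
where $C$ does not depend on $\ell$.
\end{lemma}

\begin{proof}
Let $\mu$ be a bounded primitive of $\eta$ on $\wt{M}$ and put $\nu=\lambda-\mu$.
Since $\lvert\int_\ell\mu\rvert\leq CL$, it suffices to estimate $\int_\ell\nu$.
By \eqref{eq:central} and \eqref{eq:curvature}, the form $\Theta'=\Theta-\nu E$ satisfies $d\Theta'+\Theta'\wedge\Theta'=0$.
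It is therefore a flat connection on the simply connected manifold $\wt{M}$.
Hence the solution of
\[
	\dot{U}=U\,\Theta'(\dot{\ell}),\qquad U(0)=I,
\]
satisfies $U(1)=I$.
Let $W$ solve $\dot{W}=W\,\Theta(\dot{\ell})$ with $W(0)=I$, and put $a(t)=\int_0^t\nu(\dot{\ell})\,ds$.
Differentiating and using \eqref{eq:central}, we find $U(t)=W(t)(I-a(t)E)$.
Thus $W(1)=I+a(1)E$.

A product of more than $w$ elements of $\End^+$ vanishes, so the Picard series of $W$ is finite.
We obtain
\[
	\left(\int_\ell\nu\right)E=\sum_{k=1}^{w}\,\int_{0\leq t_1\leq\cdots\leq t_k\leq 1}
	\Theta\bigl(\dot{\ell}(t_1)\bigr)\cdots\Theta\bigl(\dot{\ell}(t_k)\bigr)\,dt_1\cdots dt_k.
\]
The form $\Theta$ is bounded, so the $k$th term has norm at most $CL^k$.
This is enough for $k\leq w-1$.
A product of exactly $w$ elements of $\End^+$ equals the product of their $\End^1$-components.
So in the last term we may replace $\Theta$ by $\alpha=dh$.
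Integration in $t_1$ then turns the first factor into $h(\ell(t_2))-h(\ell(0))$.
Hence the last term has norm at most $CDL^{w-1}$.
Since $E\neq 0$, the lemma follows.
\end{proof}


\section{Main result}\label{section:main}

We first state the general theorem.
We then deduce its consequences for tori and for nilpotent fundamental groups, and finally we prove it.

\subsection{Main theorem}

\begin{theorem}\label{theorem:main2}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $m$ with $\pi_2(M)=0$, and assume that $\omega$ has depth at most $w$, where $w\geq 2$.
Let $f\in\Symp_0(M,\omega)\setminus\{\id\}$ have a fixed point of contractible type.
Then the following hold.
\begin{enumerate}
	\item[(i)] $\Gamma_n(f)/n^{1/w}\to\infty$ as $n\to\infty$.
	\item[(ii)] There is a constant $c>0$ such that for all $n\geq 2$,
	\[
		\max_{1\leq j\leq n}\frac{\Gamma_j(f)}{j^{1/w}}\geq c\,(\log n)^{1/(w(m+3))}.
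	\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{corollary:nilpotent}
Let $(M,\omega)$ be a closed connected symplectic manifold with $\pi_2(M)=0$ and virtually nilpotent fundamental group.
Let $f\in\Symp_0(M,\omega)\setminus\{\id\}$ have a fixed point of contractible type.
Then $\Gamma_n(f)/v(n)\to\infty$.
\end{corollary}

\begin{example}\label{example}
(i)\: Suppose that
\[
	\omega=\alpha_1\wedge\beta_1+\cdots+\alpha_r\wedge\beta_r+\eta,
\]
where the $\alpha_i$ and $\beta_i$ are closed $1$-forms and $\eta$ is hyperbolic.
Then $\omega$ has depth at most $2$.
Indeed, take $V^0=\R$, $V^1=\R^r$ and $V^2=\R$.
Let $\Theta$ map $V^0$ to $V^1$ by the column $(\beta_i)$, and $V^1$ to $V^2$ by the row $(\alpha_i)$.
Then \eqref{eq:curvature} holds, with $E$ the map that sends $V^0$ identically onto $V^2$.

(ii)\: The case (i) includes the product of a linear symplectic torus with any symplectically hyperbolic manifold,
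for instance with a product of surfaces of genus at least two.
It also includes every closed connected symplectic submanifold with $\pi_2=0$ of such a product.
\end{example}


\subsection{Proofs of Theorem \ref{theorem:main} and Corollary \ref{corollary:nilpotent}}

Here we take Theorem \ref{theorem:main2} for granted.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
A translation-invariant $2$-form is a sum of products of translation-invariant $1$-forms, and these are closed.
By Example \ref{example}\,(i), $\omega$ has depth at most $2$.
Since $f$ is Hamiltonian, it has a fixed point of contractible type.
Now apply Theorem \ref{theorem:main2} with $w=2$ and $m=2d$.
\end{proof}

For the corollary we have to compare the depth with the filling function.

\begin{lemma}\label{lemma:key}
Assume that $\Lambda=\pi_1(M)$ is torsion-free and nilpotent.
Then there is an integer $w\geq 2$ such that $\omega$ has depth at most $w$ and $v(n)\leq Cn^{1/w}$ for all $n\geq 1$.
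\end{lemma}

\begin{proof}
By Malcev's theorem (see \cite[Chapter II]{R}), $\Lambda$ is a cocompact lattice in a simply connected nilpotent Lie group $G$.
Choose a smooth map $F\colon M\to\Lambda\backslash G$ that induces the identity on fundamental groups and whose equivariant lift $\wt{F}\colon\wt{M}\to G$ sends $p$ to the unit $e$.
Since $\pi_2(M)=0$, the map $F$ induces an isomorphism on $H^2(\,\cdot\,;\R)$.
By Nomizu's theorem \cite{N}, every real cohomology class of $\Lambda\backslash G$ has a left-invariant representative.
Hence
\[
	\omega=F^{\ast}\Omega+d\mu,
\]
where $\mu$ is a $1$-form on $M$ and $\Omega$ is a $2$-cocycle on the Lie algebra $\mathfrak{g}$ of $G$.

Let $\wh{\mathfrak{g}}=\mathfrak{g}\oplus\R Z$ be the central extension in which the bracket of $X,Y\in\mathfrak{g}$ is $[X,Y]_{\mathfrak{g}}+\Omega(X,Y)Z$.
It is nilpotent.
Let $\wh{\mathfrak{g}}=\wh{\mathfrak{g}}_1\supset\wh{\mathfrak{g}}_2\supset\cdots$ be its lower central series,
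and let $w$ be the largest integer with $Z\in\wh{\mathfrak{g}}_w$.
The extension does not split, because $[\omega]\neq 0$.
Hence $w\geq 2$.

We first show that $\omega$ has depth at most $w$, using Birkhoff's representation \cite{Bi}.
Choose an ordered basis of $\wh{\mathfrak{g}}$ that contains $Z$ and is adapted to the lower central series.
Give weight $k$ to the basis vectors in $\wh{\mathfrak{g}}_k\setminus\wh{\mathfrak{g}}_{k+1}$.
The ordered monomials in these vectors form a basis of the universal enveloping algebra $\mathcal{U}$.
Let $\mathcal{U}_k$ be the span of those of total weight at least $k$.
Reordering a monomial does not lower its weight, since $[\wh{\mathfrak{g}}_k,\wh{\mathfrak{g}}_l]\subset\wh{\mathfrak{g}}_{k+l}$.
Therefore $\mathcal{U}_k\,\mathcal{U}_l\subset\mathcal{U}_{k+l}$.

Put $V=\mathcal{U}/\mathcal{U}_{w+1}$, graded by the weights of the ordered monomials.
Left multiplication gives a representation $\varrho\colon\wh{\mathfrak{g}}\to\End^+$.
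The endomorphism $E=\varrho(Z)$ sends $1$ to $Z$ and kills all monomials of positive weight, so it is a non-zero element of $\End^w$.
Let $\Theta_0$ be the left-invariant form on $G$ given by $\Theta_0(X)=\varrho(X)$ for $X\in\mathfrak{g}$.
For $X,Y\in\mathfrak{g}$ we have
\[
	(d\Theta_0+\Theta_0\wedge\Theta_0)(X,Y)=-\varrho([X,Y]_{\mathfrak{g}})+[\varrho(X),\varrho(Y)]=\Omega(X,Y)E.
\]
By \eqref{eq:central}, the form $\Theta=F^{\ast}\Theta_0+\mu E$ satisfies \eqref{eq:curvature} with $\eta=0$.

It remains to bound $v$.
Let $\wh{G}$ be the simply connected group with Lie algebra $\wh{\mathfrak{g}}$, and let $\pi\colon\wh{G}\to G$ be the projection.
We give both groups left-invariant metrics.
Since $Z\in\wh{\mathfrak{g}}_w$, Guivarc'h's estimate \cite{G} provides, for each $t\geq 1$, a path $b$ from the unit to $\exp(tZ)$ of length at most $Ct^{1/w}$.
Let $\zeta$ be the left-invariant $1$-form on $\wh{G}$ with $\zeta(Z)=1$ and $\zeta|_{\mathfrak{g}}=0$, and let $\lambda_G$ be a primitive of $\Omega$ on $G$.
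Then $\zeta+\pi^{\ast}\lambda_G$ is closed, hence exact.
Its integral along $s\mapsto\exp(sZ)$, $0\leq s\leq t$, equals $t$.
So the loop $\ell=\pi\circ b$ satisfies
\[
	\int_\ell\lambda_G=t-\int_b\zeta\geq t-Ct^{1/w}.
\]

Cut $\ell$ into at most $Ct^{1/w}$ arcs of length at most one.
Choose elements $g_i\in\Lambda$ within bounded distance of the division points, the first and the last being $e$.
The elements $g_i^{-1}g_{i+1}$ lie in a fixed finite set.
Hence consecutive points $g_ip$ can be joined in $\wt{M}$ by paths of bounded length.
These paths form a loop $\ell'$, based at $p$, of length at most $s=Ct^{1/w}$.
As a $1$-chain, $\wt{F}\circ\ell'-\ell$ is a sum of at most $Ct^{1/w}$ loops of bounded length.
Each of them encloses a bounded $\Omega$-area, because $\Omega$ is left-invariant.
Using the primitive $\wt{F}^{\ast}\lambda_G+\mu$ of $\omega$, we see that the area of $\ell'$ is at least $t-Ct^{1/w}$.
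This exceeds $t/2$ for large $t$.

Since $\ell'$ lies in $B(s)$, its area is at most $su(s)$.
Thus $v(t/2)\leq s=Ct^{1/w}$ for all large $t$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:nilpotent}]
The finitely generated group $\pi_1(M)$ has a torsion-free nilpotent subgroup of finite index.
Let $M'$ be the corresponding finite cover.
Take a symplectic isotopy from $\id$ to $f$ along which some fixed point traces a contractible loop, and lift it to $M'$.
Its endpoint $f'\neq\id$ has a fixed point of contractible type, and $\Gamma_n(f')=\Gamma_n(f)$.
The manifolds $M$ and $M'$ have the same universal cover, and hence the same filling function.
The claim now follows from Lemma \ref{lemma:key} and Theorem \ref{theorem:main2}\,(i), applied to $f'$.
\end{proof}

\begin{remark}\label{remark}
(i)\: Under the hypotheses of Corollary \ref{corollary:nilpotent}, the same argument with Theorem \ref{theorem:main2}\,(ii) shows that
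$\Gamma_n(f)\geq v(n)(\log n)^{\kappa}$ for infinitely many $n$, where $\kappa>0$ depends only on $(M,\omega)$.

(ii)\: The fixed point hypothesis cannot be dropped.
Translations of a torus have bounded growth, and A. Borichev \cite{Bo} constructed area-preserving maps of $\T^2$ whose growth is unbounded but arbitrarily slow.
\end{remark}


\subsection{Proof of Theorem \ref{theorem:main2}}

We write $\Gamma_n=\Gamma_n(f)$.
Take $\tilde{f}$, $x$ and $y$ as in Theorem \ref{theorem:action}, put $\delta=\lvert\delta(\tilde{f};x,y)\rvert>0$, and fix a smooth path $\gamma$ from $x$ to $y$.
With $h$ as in Lemma \ref{lemma:area}, define the \textit{displacement}
\[
	\Delta_n=h\circ\tilde{f}^n-h\qquad(n\geq 0).
\]
Its differential is $(f^n)^{\ast}\alpha-\alpha$.
This form is exact on $M$, because $f$ is isotopic to the identity.
Hence $\Delta_n$ descends to a function $M\to\End^1$.
By definition,
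\begin{equation}\label{eq:cocycle}
	\Delta_{n+j}=\Delta_j+\Delta_n\circ f^j.
\end{equation}
Moreover, $\Delta_n(x)=0$, and therefore
\begin{equation}\label{eq:lipschitz}
	\lVert d\Delta_n\rVert_{\infty}\leq C\Gamma_n\quad\text{and}\quad\lVert\Delta_n\rVert_{\infty}\leq C\Gamma_n.
\end{equation}

Consider the loop that runs along $\tilde{f}^n\circ\gamma$ and returns along $\gamma$.
Its length is at most $C\Gamma_n$, and its area is $\pm n\delta$ by \eqref{eq:homogeneity}.
Since
\[
	h\bigl(\tilde{f}^n(\gamma(s))\bigr)-h(x)=\Delta_n(\gamma(s))+h(\gamma(s))-h(x),
\]
the quantity $D$ of Lemma \ref{lemma:area} is at most $C+\max_{\gamma}\lvert\Delta_n\rvert$ for this loop.
We obtain the basic inequality
\begin{equation}\label{eq:basic}
	n\delta\leq C\,\Gamma_n^{w-1}\Bigl(1+\max_{\gamma}\lvert\Delta_n\rvert\Bigr).
\end{equation}
Together with \eqref{eq:lipschitz}, it gives $\Gamma_n\geq cn^{1/w}$.
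In particular, $\Gamma_n\to\infty$.
To go further, we improve the second estimate in \eqref{eq:lipschitz}.

\begin{lemma}\label{lemma:dichotomy}
Either $\Gamma_n\geq cn$ for all $n$, or $\lVert\Delta_n\rVert_{\infty}/\Gamma_n\to 0$.
\end{lemma}

\begin{proof}
Suppose that the second alternative fails.
By \eqref{eq:lipschitz} and the Arzel\`a--Ascoli theorem, a subsequence of $\Delta_n/\Gamma_n$ converges uniformly to a function $\sigma$ that is not identically zero.
Two applications of \eqref{eq:cocycle} to $\Delta_{n+1}$ give
\[
	\Delta_n\circ f-\Delta_n=\Delta_1\circ f^n-\Delta_1.
\]
The right-hand side is bounded uniformly in $n$, while $\Gamma_n\to\infty$.
Hence $\sigma\circ f=\sigma$.

Choose $z$ with $\sigma(z)\neq 0$, and fix $q\geq 1$ with $\lVert\Delta_q/\Gamma_q-\sigma\rVert_{\infty}\leq\lvert\sigma(z)\rvert/2$.
Since $\sigma$ is constant along the orbit of $z$, we have
\[
	\bigl\lvert\Delta_q(f^{iq}(z))-\Gamma_q\,\sigma(z)\bigr\rvert\leq\tfrac12\Gamma_q\lvert\sigma(z)\rvert\quad\text{for all $i\geq 0$.}
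\]
Write $n=Jq+r$ with $0\leq r<q$.
By \eqref{eq:cocycle},
\[
	\lvert\Delta_n(z)\rvert=\Bigl\lvert\,\sum_{i=0}^{J-1}\Delta_q(f^{iq}(z))+\Delta_r(f^{Jq}(z))\Bigr\rvert
	\geq\tfrac12J\,\Gamma_q\lvert\sigma(z)\rvert-q\lVert\Delta_1\rVert_{\infty}.
\]
By \eqref{eq:lipschitz}, we get $\Gamma_n\geq cn$ for all large $n$.
Since $\Gamma_n\geq 1$, this holds for all $n$ after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main2}\,\textup{(i)}]
In the first case of Lemma \ref{lemma:dichotomy}, the claim holds because $w\geq 2$.
In the second case, \eqref{eq:basic} gives
\[
	\frac{n}{\Gamma_n^w}\leq\frac{C}{\delta}\cdot\frac{1+\lVert\Delta_n\rVert_{\infty}}{\Gamma_n}\to 0.\qedhere
\]
\end{proof}

For part (ii), we show that the displacements at different dyadic times are almost orthogonal.
Fix an integer $N\geq 1$, and put
\[
	\beta=\frac1w,\qquad K=\max_{0\leq k\leq N}\frac{\Gamma_{2^k}}{2^{\beta k}},\qquad
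	\sigma_k=\frac{\Delta_{2^k}}{K2^{\beta k}}\quad(0\leq k\leq N).
\]
Then $K\geq 1$.
From now on, all constants are independent of $N$ and $K$.
By \eqref{eq:lipschitz}, there is a constant $C_0$ such that each $\sigma_k$ is $C_0$-Lipschitz and bounded by $C_0$.

\begin{lemma}\label{lemma:bessel}
For every measurable set $B\subset M$,
\[
	\sum_{k=0}^{N}\left\lvert\int_B\sigma_k\,d\!\vol\right\rvert^2\leq C\vol(B).
\]
\end{lemma}

\begin{proof}
It suffices to treat each coordinate of $\End^1$ separately, so we may assume that $\Delta_n$ is real-valued.
The operator $T\phi=\phi\circ f$ is unitary on $L^2(M;\mathbb{C})$.
We write its spectral parameter as $e^{i\theta}$ with $\theta\in(-\pi,\pi]$.
By \eqref{eq:cocycle}, $\Delta_n=(I+T+\cdots+T^{n-1})\Delta_1$.
This operator corresponds to the multiplier
\[
	s_n(\theta)=\sum_{l=0}^{n-1}e^{il\theta},\qquad\lvert s_n(\theta)\rvert=\left\lvert\frac{\sin(n\theta/2)}{\sin(\theta/2)}\right\rvert.
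\]
Partition $(-\pi,\pi]$ into the sets
\[
	I_j=\{\,2^{-j-1}\pi<\lvert\theta\rvert\leq 2^{-j}\pi\,\}\quad(0\leq j<N),\qquad I_N=\{\,\lvert\theta\rvert\leq 2^{-N}\pi\,\},
\]
and let $P_0,\ldots,P_N$ be the corresponding spectral projections of $T$.

Recall that $2t/\pi\leq\sin t\leq t$ for $0\leq t\leq\pi/2$.
For $\theta\in I_j$ and $0\leq j,k\leq N$, it follows that
\[
	\lvert s_{2^j}(\theta)\rvert\geq\frac{2}{\pi}\,2^j\quad\text{and}\quad\lvert s_{2^k}(\theta)\rvert\leq 2^{\min(j,k)+1}.
\]
The first inequality gives
\[
	\lVert P_j\Delta_1\rVert_{L^2}\leq\frac{\pi}{2}\,2^{-j}\lVert\Delta_{2^j}\rVert_{L^2}\leq CK2^{(\beta-1)j}.
\]
The second one then gives
\[
	\lVert P_j\sigma_k\rVert_{L^2}\leq C\,2^{\min(j,k)+(\beta-1)j-\beta k}\leq C\,2^{-\beta\lvert j-k\rvert}.
\]
In the last step, the exponent equals $-\beta(k-j)$ for $j\leq k$ and $-(1-\beta)(j-k)$ for $j\geq k$, and we used $\beta\leq 1/2$.
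Thus for every $\phi\in L^2(M;\mathbb{C})$,
\[
	\lvert\langle\sigma_k,\phi\rangle\rvert\leq\sum_{j=0}^N\lVert P_j\sigma_k\rVert_{L^2}\lVert P_j\phi\rVert_{L^2}
	\leq C\sum_{j=0}^N2^{-\beta\lvert j-k\rvert}\lVert P_j\phi\rVert_{L^2}.
\]
Young's convolution inequality yields
\[
	\sum_{k=0}^N\lvert\langle\sigma_k,\phi\rangle\rvert^2\leq C\sum_{j=0}^N\lVert P_j\phi\rVert_{L^2}^2=C\lVert\phi\rVert_{L^2}^2.
\]
It remains to take $\phi$ to be the indicator function of $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main2}\,\textup{(ii)}]
Apply \eqref{eq:basic} with $n=2^k$ and divide by $2^k$.
Since $\Gamma_{2^k}\leq K2^{\beta k}$ and $K\geq 1$, there is a constant $C_1$ such that
\[
	\delta\leq C_1K^w\Bigl(2^{-\beta k}+\max_{\gamma}\lvert\sigma_k\rvert\Bigr)\qquad(0\leq k\leq N).
\]
After increasing $C_1$, we may assume that
\[
	\varepsilon=\frac{\delta}{2C_1K^w}\leq 1.
\]
Call an index $k\in\{0,\ldots,N\}$ \textit{large} if $2^{-\beta k}\leq\varepsilon$.
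At most $C/\varepsilon$ indices are not large.
For every large $k$ we have $\max_{\gamma}\lvert\sigma_k\rvert\geq\varepsilon$.

Cover the projection of $\gamma$ to $M$ by at most $C/\varepsilon$ balls of radius $\varepsilon/(4C_0)$.
Each of them has volume at least $c\,\varepsilon^m$.
If $k$ is large, then one of these balls $B$ contains a point $z$ with $\lvert\sigma_k(z)\rvert\geq\varepsilon$.
On $B$, the function $\sigma_k$ differs from $\sigma_k(z)$ by at most $\varepsilon/2$.
Hence
\[
	\left\lvert\int_B\sigma_k\,d\!\vol\right\rvert^2\geq\frac{\varepsilon^2}{4}\vol(B)^2\geq c\,\varepsilon^{m+2}\vol(B).
\]
By Lemma \ref{lemma:bessel}, a given ball can occur in this way for at most $C\varepsilon^{-m-2}$ indices $k$.
Summing over the balls and adding the indices that are not large, we obtain
\[
	N+1\leq C\varepsilon^{-m-3}\leq CK^{w(m+3)}.
\]
Finally, given $n\geq 2$, take $N=\lfloor\log_2n\rfloor$.
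Then $N+1\geq\log n$, and therefore
\[
	\max_{1\leq j\leq n}\frac{\Gamma_j}{j^{1/w}}\geq K\geq c\,(\log n)^{1/(w(m+3))}.\qedhere
\]
\end{proof}


\end{document}
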